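\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\fh}{\mathfrak h}
\newcommand{\TT}{\mathbb T^2}
\newcommand{\Lin}{\mathsf L}
\newcommand{\off}{\mathrm{off}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ev}[1]{\langle #1\rangle_{\Psi}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks

\begin{document}
\title{Derivation of the Theory of Charged Quantum Hall Skyrmions\\ from the Coulomb Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}
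\maketitle

\begin{abstract}
\noindent
We study electrons with spin in the lowest Landau level of a torus with $N$ flux quanta, near filling factor one. They interact by the Coulomb potential, with no cutoff and no mean-field scaling. Sondhi, Karlhede, Kivelson and Rezayi predicted that a slowly varying spin texture carries an excess electron density equal to its topological density, and that it is governed by a sigma model in which this charge interacts with itself. We prove this for the many-body dynamics as $N\to\infty$, as long as the texture stays smooth. The expected number of electrons in a smoothly bounded region, which is of order $N$, is determined up to an error $N^{-1}\log N$. This accuracy also resolves the Coulomb self-interaction of the texture. For ground states in a pinning field we derive the effective energy with the same error. The proof carries the counting functional of Leopold and Pickl \cite{LP} over to strongly interacting fermions.
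\end{abstract}

\noindent\textbf{MSC class:} 81V70, 35Q40, 82C10, 82D40

\section{Setting of the problem}

In 1993 Sondhi, Karlhede, Kivelson and Rezayi \cite{SKKR}, building on \cite{LK}, proposed that an electron added to a filled, spin-polarized Landau level spreads out into a smooth twist of the magnetization, called a skyrmion. Their effective theory identifies the excess electron density with the topological density of the magnetization. Its energy is that of a nonlinear sigma model plus the electrostatic energy of this charge. Evidence for skyrmions was found soon afterwards \cite{Barrett}, and the theory has become the standard description of quantum Hall ferromagnets. Its microscopic justification, however, rests on Slater determinants as trial states, although a Landau level has no kinetic energy and hence no small coupling constant. In this paper we derive the theory from the many-electron Schr\"odinger equation.

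Let $\TT=\mathbb R^2/\mathbb Z^2$ carry a constant magnetic field with $N$ flux quanta. The magnetic length is
\[
\ell=(2\pi N)^{-1/2}.
\]
The lowest Landau level $\mathfrak l$ has dimension $N$. We denote the projection onto it by $\Pi$ and put $\fh=\mathfrak l\otimes\mathbb C^2$. For $k,j\in\Lambda:=2\pi\mathbb Z^2$ one has the standard relations \cite{GMP,Haldane}
\begin{equation}\label{weyl}
\Pi e^{ik\cdot x}\Pi=g_kW_k,\qquad g_k=e^{-\ell^2|k|^2/4},\qquad W_kW_j=e^{-i\ell^2k\wedge j/2}\,W_{k+j}.
\end{equation}
Here the magnetic translations $W_k$ are unitary, $k\wedge j=k_1j_2-k_2j_1$, and the sign of the phase fixes the orientation of the field. If $k\in N\Lambda$, then $W_k$ is a multiple of the identity. Otherwise it is traceless.

States of $n$ electrons are unit vectors in $\bigwedge^n\fh$. For an operator $A$ on $\fh$ let $\Gamma(A)=\sum_{i=1}^nA_i-\frac12\Tr A$. The periodic Coulomb potential is $V(x)=\sum_{k\ne0}2\pi|k|^{-1}e^{ik\cdot x}$, so the interaction is $\sum_{i<j}\ell V(x_i-x_j)$ in the energy unit $e^2/\ell$. Its projection to $\bigwedge^n\fh$ equals, up to an additive constant,
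\begin{equation}\label{HC}
H_C=\frac12\sum_{k\in\Lambda}v_k\,\Gamma(W_k)^*\Gamma(W_k),\qquad v_k=\frac{2\pi\ell}{|k|}\,g_k^2,\quad v_0=0 .
\end{equation}
We add a smooth electrostatic potential $\phi:\TT\to\mathbb R$ and a smooth Zeeman field $z:\TT\to\mathbb R^3$. With the Pauli matrices $\sigma$, the Schr\"odinger equation on the time scale of long spin waves is
\begin{equation}\label{schr}
i\ell^2\partial_t\Psi_t=H_N\Psi_t,\qquad H_N=H_C+\Gamma(h_1),\qquad h_1=\Pi\Big(\phi-\frac{\ell^2}2z\cdot\sigma\Big)\Pi .
\end{equation}
Measured in magnetic lengths, the interaction does not depend on $N$ and the torus has side $\sqrt{2\pi N}$. Thus $N\to\infty$ is a limit of large volume and long wavelength.

A spin texture is a smooth map $m:\TT\to S^2$. Its topological density and its degree are
\[
\cQ[m]=\frac1{4\pi}\,m\cdot(\partial_1m\times\partial_2m),\qquad \deg m=\int\cQ[m]\in\mathbb Z .
\]
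With $\mu=\frac14\sqrt{\pi/2}$, the energy proposed in \cite{SKKR} is
\begin{equation}\label{energy}
\cE[m]=\cE_C[m]+\int\phi\,\cQ[m]-\frac1{4\pi}\int z\cdot m,\qquad
\cE_C[m]=\frac\mu{8\pi}\int|\nabla m|^2+\frac\ell2\int\cQ[m]\,\big(V*\cQ[m]\big).
\end{equation}
Writing $\{a,a'\}=\partial_1a\,\partial_2a'-\partial_2a\,\partial_1a'$, the corresponding equation of motion is
\begin{equation}\label{skkr}
\partial_tm=\big\{\phi+\ell\,V*\cQ[m],\,m\big\}+m\times(\mu\Delta m+z).
\end{equation}
The first term is the Hall drift of the texture in the external electric field and in the field of its own charge. The second is the Landau--Lifshitz precession.

\section{Main result}

Let $\gamma_t$ be the one-particle density matrix of $\Psi_t$, normalized to $\Tr\gamma_t=n$. We compare it with
\[
P[m]=\tfrac12\Pi(1+m\cdot\sigma)\Pi .
\]
We work with the following class of solutions of the effective equation.

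\begin{definition}
$\mathcal G$ is the set of sequences $m=m_N:[0,T]\times\TT\to S^2$ such that all derivatives of $m$ are bounded uniformly in $N$, and \eqref{skkr} holds up to a remainder which is $O(\ell^2)$ together with all its derivatives.
\end{definition}

\noindent
Every smooth solution $m^{(0)}$ of \eqref{skkr} with $\ell=0$ gives an element $m=m^{(0)}+O(\ell)$ of $\mathcal G$ with the same initial value and the same $T$, see Lemma~\ref{lem:linear}. For $\phi=0$ and $z=0$, such a solution exists locally in time for every initial texture \cite{DW}.

\begin{theorem}\label{thm:dyn}
Let $m\in\mathcal G$ and $n=N+\deg m_0$, and let $\Psi_t$ solve \eqref{schr}. Put
\[
a_N=N^{-1}\Tr\big|\gamma_0-P[m_0]\big|,\qquad b_N=\big|\langle\Psi_0,H_C\Psi_0\rangle-\cE_C[m_0]\big|,\qquad
\varepsilon_N=a_N+b_N+\frac{\log N}N,
\]
and let $f\in C^\infty(\TT)$. There is a constant $C$, independent of $N$ and $\Psi_0$, such that for all large $N$ and all $t\in[0,T]$
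\begin{align}
N^{-1}\Tr\big|\gamma_t-P[m_t]\big|&\le C\sqrt{\varepsilon_N},\label{m1}\\
\Big|\frac1N\Big\langle\Psi_t,\sum_{i=1}^nf(x_i)\sigma_i\,\Psi_t\Big\rangle-\int f\,m_t\Big|&\le C\varepsilon_N,\label{m2}\\
\Big|\Big\langle\Psi_t,\sum_{i=1}^nf(x_i)\,\Psi_t\Big\rangle-N\int f-\int f\,\cQ[m_t]\Big|&\le C\varepsilon_N,\label{m3}\\
\Big\|\Big(\Gamma(\Pi f\Pi)-\int f\,\cQ[m_t]\Big)\Psi_t\Big\|^2&\le C\sqrt N\,\varepsilon_N.\label{m4}
\end{align}
The operator $P[m_0]$ has exactly $n$ eigenvalues above $1/2$. If $\Psi_0$ is the Slater determinant of the corresponding eigenvectors, then $\varepsilon_N\le CN^{-1}\log N$.
\end{theorem}

\begin{theorem}\label{thm:gs}
Let $m$ be a spin texture, $n=N+\deg m$, $\phi=0$ and $z=\lambda m-\mu\Delta m$, where the constant $\lambda$ is large enough depending on $m$. Then
\[
\inf\operatorname{spec}H_N=\cE[m]+O(N^{-1}\log N).
\]
Every ground state satisfies \eqref{m1} and \eqref{m4} with $m_t=m$ and $\varepsilon_N=N^{-1}\log N$.
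\end{theorem}

\begin{remark}
Estimates \eqref{m3} and \eqref{m4} are not divided by $N$. They locate a charge of order one on a background of $N$ electrons. If $\varepsilon_N=o(N^{-1/2})$, then by \eqref{m4} the projected charge has vanishing variance.
\end{remark}

\begin{remark}
The Coulomb terms in \eqref{energy} and \eqref{skkr} are of order $N^{-1/2}$. They are therefore resolved by Theorem~\ref{thm:gs} and, for Slater data, by \eqref{m2} and \eqref{m3}.
\end{remark}

\begin{remark}
The restriction to the lowest Landau level is part of the model. We do not treat singular solutions of \eqref{skkr}. Theorem~\ref{thm:gs} needs the pinning field and does not identify the lowest charged state at $z=0$.
\end{remark}

\section{Comparison with the literature}

The exact one-magnon states, which determine $\mu$, were found by Bychkov, Iordanskii and Eliashberg \cite{BIE} and by Kallin and Halperin \cite{KH}. Moon et al.\ \cite{Moon} computed the charge and the energy of rotated Slater determinants by a gradient expansion. Fertig, Brey, C\^ot\'e and MacDonald \cite{FBCM} studied Hartree--Fock skyrmions, and Pasquier \cite{Pasquier} described them as projections in a noncommutative algebra. Our Lemma~\ref{lem:semi} is a version of these calculations with error bounds. For a contact interaction, MacDonald, Fertig and Brey \cite{MFB} found exact stationary skyrmion states. These works do not control the correlations that the Coulomb interaction produces in a texture, in which a finite fraction of all spins is turned.

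Rigorous derivations of time-dependent Hartree--Fock theory, such as \cite{BPS,PP,BBPPT}, and of the magnetic Vlasov equation \cite{CS} concern mean-field regimes. There the exchange term is a correction, whereas here it produces the leading term $\mu\,m\times\Delta m$. For localized spins, Landau--Lifshitz equations were derived in mean-field and large-spin limits in \cite{MPS,FKL}. Those models have no electric charge. We know of no earlier rigorous derivation of \eqref{skkr}, or of the relation between charge and topology, for electrons with Coulomb interaction.

Our starting point is the derivation of the Maxwell--Schr\"odinger equations by Leopold and Pickl \cite{LP}, which extends the counting method of \cite{Pickl}. They add to the fraction of excited particles the energy of the field fluctuations, and they control singular terms through the conserved energy. Their estimates split the field into creation and annihilation parts and pay a commutator for reordering them. We follow this scheme, with the electrostatic field of particles and holes in place of the radiation field. Fermionic counting and the particle-hole transformation are taken from \cite{PP,BBPPT,BPS}. Instead of the energy variance of \cite{LP} we use a modulated energy, as in \cite{Brenier,DS}. The symmetrization in \eqref{drift} is familiar from commutator estimates such as those in \cite{Serfaty}. The main new estimates are Lemmas~\ref{lem:charge} and~\ref{lem:pair}.

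\section{Notations}

Throughout, $N$ is large, and constants $C$ are independent of $N$, $t$ and the state. We write
\[
\ev O=\langle\Psi,O\Psi\rangle,\qquad \jb k=1+|k|,\qquad S(k,j)=\sin(\ell^2k\wedge j/2),\qquad\delta=N^{-1}\log N .
\]
By \eqref{weyl}, $[W_k,W_j]=-2iS(k,j)W_{k+j}$. The letters $\tau,\tau'$ denote $2\times2$ matrices of norm at most one. An operator on $\fh$ is called \emph{scalar} if it acts trivially on the spin.

Let $e_x\in\mathfrak l$ represent evaluation at $x$ and put $E_x=|e_x\rangle\langle e_x|$. Then $\Pi f\Pi=\int f(x)E_x\,dx$, and \eqref{weyl} gives
\begin{equation}\label{Ex}
E_x=\sum_kg_ke^{-ik\cdot x}W_k,\qquad\int E_x\,dx=1,\qquad\|e_x\|^2=N\big(1+O(e^{-\pi N/2})\big).
\end{equation}

Every operator on $\fh$ has a unique expansion $X=\sum_jX_jW_j$ with $2\times2$ matrices $X_j$, where $j$ runs through a fixed set of shortest representatives of $\Lambda/N\Lambda$. The norms $\|X\|_s=\sum_j\jb j^s|X_j|$ are submultiplicative and dominate the operator norm $\|X\|$. We write $X=\cO(\ell^a)$ if $\|X\|_s\le C_s\ell^a$ for all $s$. For a smooth matrix function $a=\sum_{k\in\Lambda}\hat a_ke^{ik\cdot x}$ let $\Op(a)=\sum_k\hat a_kW_k$. Taylor expansion in \eqref{weyl} gives
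\begin{equation}\label{moyal}
\begin{gathered}
\Op(a)\Op(a')=\Op\big(aa'+\tfrac{i\ell^2}2\{a,a'\}\big)+\cO(\ell^4),\qquad
\Pi a\Pi=\Op\big(a+\tfrac{\ell^2}4\Delta a\big)+\cO(\ell^4),\\
\Tr\Op(a)=N\int\operatorname{tr}a+O(N^{-1}),\qquad \Tr_{\mathfrak l}\big(E_x\Op(a)\big)=Na(x)+O(1).
\end{gathered}
\end{equation}
It also gives
\begin{equation}\label{comm}
\|Y-W_kYW_k^*\|_s\le\ell^2|k|\,\|Y\|_{s+1},\qquad
\|[X,Y]\|_s\le\ell^2\|X\|_{s+1}\|Y\|_{s+1}\quad\text{for scalar }X .
\end{equation}
Since $\jb k\le C\jb{\ell k}^2\jb{\operatorname{dist}(k,N\Lambda)}$, we have
\begin{equation}\label{trace}
|\Tr(W_kX)|\le C_sN\,\|X\|_s\,\jb{\ell k}^{2s}\jb k^{-s}.
\end{equation}

\section{Organization of the proof}

For a texture $m$, let $p$ be the spectral projection of $P[m]$ onto $(1/2,\infty)$, let $q=1-p$, and let $\Omega$ be the Slater determinant of $p$. We set $A^\off=pAq+qAp=[p,[p,A]]$. The proof has three parts.
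\begin{itemize}
\item[(a)] Sections~\ref{sec:beta} and~\ref{sec:rdm} introduce a functional $\beta$ which measures the distance of $\Psi$ from $\Omega$, and show that it controls the left sides of \eqref{m1} and \eqref{m4}.
\item[(b)] Section~\ref{sec:dt} proves $\beta(t)\le C(\beta(0)+\delta)$. The main obstacle is that a non-constant texture creates pairs of magnons at all wavelengths down to $\ell$.
\item[(c)] Section~\ref{sec:init} bounds $\beta(0)$. In Section~\ref{sec:proof} a duality argument gives \eqref{m2} and \eqref{m3}.
\end{itemize}

We first record the properties of $\Omega$. Define the linear map
\[
\cV(X)=X_H+\sum_kv_k(X-W_k^*XW_k),\qquad X_H=\sum_kv_k\Tr(W_k^*X)\,W_k .
\]
It is symmetric for the pairing $\Tr XY$, and $X_H$ is scalar. Wick's rule gives, for every Slater determinant,
\begin{equation}\label{HF}
\langle\Omega,H_C\Omega\rangle=\tfrac12\Tr\big((p-\tfrac12)h\big),\qquad h:=\cV(p-\tfrac12).
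\end{equation}
The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:semi}
\begin{itemize}
\item[(i)] $\Tr p=N+\deg m$, and with $m'=\frac14(\Delta m-(m\cdot\Delta m)m)$,
\[
p-\tfrac12=\tfrac12\Op\big((m+\ell^2m')\cdot\sigma+N^{-1}\cQ[m]\big)+\cO(\ell^4).
\]
\item[(ii)] If $X=\Op(w\cdot\sigma)+\cO(\ell^2)$ with $w$ smooth, then $X_H=\cO(\ell)$ and
\[
\cV(X)=X_H-\mu\ell^2\Op(\Delta w\cdot\sigma)+\cO(\ell^4).
\]
Moreover, $(p-\frac12)_H=\ell\Op(V*\cQ[m])+\cO(\ell^3)$ and $h^\off=\cO(\ell^2)$.
\item[(iii)] $\langle\Omega,H_C\Omega\rangle=\cE_C[m]+O(\ell^2)$ and $\langle\Omega,H_N\Omega\rangle=\cE[m]+O(\ell^2)$.
\item[(iv)] If $m\in\mathcal G$, then $d_t(h^\off)=\cO(\ell^2)$ and $\ell^{-2}[h+h_1,p]-i\,d_tp=\cO(\ell^2)$.
\end{itemize}
\end{lemma}

\section{The counting functional}\label{sec:beta}

Let $\mathcal F$ be the fermionic Fock space over $\fh\oplus\overline\fh$, with number operator $\cN$. The annihilation operators of the two summands are $c(f)$ for particles, antilinear in $f\in\fh$, and $d(f)$ for holes, linear in $f$. Let $\mathcal F_p\subset\mathcal F$ be the Fock space over $q\fh\oplus\overline{p\fh}$. The particle-hole transformation sends $\Omega$ to the vacuum and the electron creation operator $a^*(f)$ to $c^*(qf)+d(pf)$. It identifies $\bigwedge^n\fh$, $n=\Tr p$, with the states in $\mathcal F_p$ that have equally many particles and holes. From now on $\Psi$ is such a state. The point of working in the larger space $\mathcal F$ is that the following operators do not depend on $p$.

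Define $b(A)$ and $D(A)$, linear in $A$, by
\[
b(|f\rangle\langle g|)=d(f)c(g),\qquad D(|f\rangle\langle g|)=c^*(f)c(g)-d^*(g)d(f),
\]
and put $D_k=D(W_k)$. Then $D_k^*=D_{-k}$ and $D_0\Psi=0$. The anticommutation relations give
\begin{equation}\label{algebra}
[D(A),D(B)]=D([A,B]),\qquad[D(A),b(B)]=b([A,B]),\qquad[b(A),b(B)]=0 .
\end{equation}
Together with a singular value decomposition of $A$ they also give
\begin{equation}\label{elem}
\begin{gathered}
\|b(A)\|+\|D(A)\|\le3\Tr|A|,\qquad|\ev{D(A)}|\le\|A\|\ev\cN,\\
\|b(A)\Psi\|^2\le\|A\|_{HS}^2\ev\cN,\qquad[b(A),b(A)^*]\le\|A\|_{HS}^2 .
\end{gathered}
\end{equation}
In this representation
\begin{equation}\label{split}
\Gamma(A)=A^0+A^d+A^-+A^+ ,
\end{equation}
where $A^0=\Tr A(p-\frac12)$, $A^d$ is the compression of $D(A)$ to $\mathcal F_p$, $A^-=b(pAq)$ and $A^+=((A^*)^-)^*$. On $\mathcal F_p$ we have $A^-=b([p,A])$. The vector $D(A)\Psi-A^d\Psi$ is orthogonal to $\mathcal F_p$. It is obtained by moving one particle or hole into modes that are empty in $\Psi$, so its squared norm is a one-body expectation, and
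\begin{equation}\label{leak}
0\le\|D(A)\Psi\|^2-\|A^d\Psi\|^2\le\|[p,A]\|^2\ev\cN .
\end{equation}

For an operator $O$ on $\bigwedge^n\fh$ we define its \emph{linearization} $\Lin O$. It is the unique operator of the form $\text{const}+\Gamma(X^\off)$ such that $(O-\Lin O)\Omega$ and $(O-\Lin O)^*\Omega$ are orthogonal to $\Omega$ and to all states with one particle-hole pair. These states are the first-order variations of $\Omega$ among Slater determinants. Hence the constant is $\langle\Omega,O\Omega\rangle$, and $X$ is the gradient of this expectation with respect to $p$. By \eqref{HF},
\begin{equation}\label{R}
R:=H_C-\Lin H_C=H_C-\langle\Omega,H_C\Omega\rangle-\Gamma(h^\off).
\end{equation}

\begin{definition}
We set
\[
\beta^a=N^{-1}\ev\cN=2N^{-1}\Tr q\gamma,\qquad\beta^b=\sum_kv_k\|D_k\Psi\|^2,\qquad\beta^c=\ev R,
\]
and $\beta=\beta^a+\beta^b$. We abbreviate $\Xi=\sqrt{(\beta^a+\delta)(\beta+\delta)}$.
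\end{definition}

\noindent
Thus $\beta^a$ counts particles and holes, and $\beta^b$ is twice the energy of their electrostatic field. We shall not differentiate $\beta^b$. It will be controlled by $\beta^a$ and the modulated energy $\beta^c$.

\section{Relation to reduced density matrices}\label{sec:rdm}

\begin{lemma}\label{lem:rdm}
We have $\frac12\beta^a\le N^{-1}\Tr|\gamma-p|\le\sqrt{2\beta^a}$. For $f\in C^\infty(\TT)$,
\[
\Big\|\Big(\Gamma(\Pi f\Pi)-\int f\,\cQ[m]\Big)\Psi\Big\|^2\le C\big(\sqrt N\,\beta^b+\beta^a+N^{-1}\big).
\]
\end{lemma}

\begin{proof}
The lower bound holds because $\Tr q\gamma=\Tr q(\gamma-p)$. Since $0\le\gamma\le1$, we have $\Tr(\gamma-p)^2\le2\Tr q\gamma=N\beta^a$. With $\dim\fh=2N$ this gives the upper bound.

Now apply \eqref{split} to $A=\Pi f\Pi=\sum_k\hat f_kg_kW_k$. Lemma~\ref{lem:semi}(i) and \eqref{moyal} give
\begin{equation}\label{A0}
(\Pi f\Pi)^0=\int f\,\cQ[m]+O(\ell^2).
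\end{equation}
By Cauchy--Schwarz and $D_0\Psi=0$, we have $\|A^d\Psi\|^2\le(2\pi\ell)^{-1}\beta^b\sum_k|k||\hat f_k|^2$. Finally, \eqref{comm} gives $\|[p,A]\|_{HS}^2\le C/N$, so $\|A^\pm\Psi\|^2\le C(\beta^a+N^{-1})$ by \eqref{elem}.
\end{proof}

\section{Estimates on the time derivative}\label{sec:dt}

\subsection{Preliminary estimates}

In this subsection the texture is fixed. Our aim is to show that the relevant two-body operators agree with their linearizations up to $C(\beta+\delta)$. The first lemma reflects that an area $\ell^2$ holds only boundedly many electrons.

\begin{lemma}\label{lem:pauli}
\begin{itemize}
\item[(a)] Uniformly in $k_0\in\Lambda$,
\[
\sum_k\jb{\ell k}^{-3}\Big(\|b(\tau W_{k_0+k})\Psi\|^2+\|D(\tau W_{k_0+k})\Psi\|^2\Big)\le CN^2\beta^a .
\]
\item[(b)] Let $\xi\in\Lambda$, and let $(L_k)$ be one of the families $D_k$, $b(\tau W_{\xi-k})$, $b(\tau W_{\xi-k})^*$. Let $\psi_k:\mathbb R^2\to\mathbb C$, $k\in\Lambda$, be supported in a common disc of radius $2$. Suppose that for one $\vartheta\in\mathbb R^2$ all the functions $e^{i\vartheta\cdot\kappa}\psi_k(\kappa)$ have $C^3$ norm at most one. Then for all $\eta_j\in\mathcal F$,
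\[
\sum_k\Big\|\frac1N\sum_{k'}\psi_k(\ell k')L_{k'}\eta_{k-k'}\Big\|^2\le C\sum_j\|\eta_j\|^2
\]
with an absolute constant $C$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may take $\tau=|\alpha\rangle\langle\alpha'|$ with unit vectors $\alpha,\alpha'$. Parseval's identity and \eqref{Ex} give
\[
\sum_kg_k^2\|b(\tau W_{k_0}W_k)\Psi\|^2=\int\|d(W_{k_0}e_x\otimes\alpha)\,c(e_x\otimes\alpha')\Psi\|^2dx\le2N\ev\cN .
\]
The same argument applies to both terms of $D$. This bounds the unweighted sum over any square of side $1/\ell$ by $CN^2\beta^a$. The weight is summable over these squares.

(b) Let $k_0\in\Lambda$ and $x\in\mathbb R^2$. By \eqref{weyl}, the operator $\sum_kg_{k-k_0}e^{-ik\cdot x}W_k$ equals $W_{k_0}E_{x'}$ up to a phase, for some $x'$. Hence \eqref{elem} gives
\[
\Big\|\frac1N\sum_kg_{k-k_0}e^{-ik\cdot x}L_k\Big\|\le C .
\]
By Parseval's identity, the claim follows when $\psi_k(\ell k')$ is replaced by $g_{k'-k_0}e^{-ik'\cdot x}$. Now choose $\ell k_0$ within distance one of the centre of the disc. Fourier inversion of $e^{i\vartheta\cdot\kappa}e^{|\kappa-\ell k_0|^2/4}\psi_k(\kappa)$ gives
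\[
\psi_k(\ell k')=\int_{\mathbb R^2}\tilde\psi_k(y)\,g_{k'-k_0}e^{i\ell k'\cdot(y-\vartheta)}dy,\qquad\sup_k|\tilde\psi_k(y)|\le C\jb y^{-3}.
\]
Minkowski's inequality in $y$ completes the proof.
\end{proof}

We shall use the following fact twice. Fix $0\le\nu\in C_c^\infty(\mathbb R^2)$, not identically zero. Then for $\kappa_1\in\mathbb R^2$ and $|\theta|\le2N^{1/4}$,
\begin{equation}\label{omega}
\frac1N\sum_{\kappa\in\kappa_1+\ell\Lambda}\nu(\kappa)\sin^2(\kappa\wedge\theta/2)\ge C^{-1}\min(1,|\theta|^2).
\end{equation}
Indeed, the corresponding integral is positive for $\theta\neq0$. It obeys the bound for small $\theta$ by Taylor expansion and for large $\theta$ by the Riemann--Lebesgue lemma. The Riemann sum has relative error $O(\ell\jb\theta)$.

The weight in $\beta^b$ is Gaussian. The next lemma shows that $\beta$ nevertheless controls the charge at high momenta. It also bounds the mean charge \emph{linearly} in $\beta$, because charge comes in integer units.

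\begin{lemma}\label{lem:charge}
There is an absolute constant $r\ge4$ such that
\begin{align}
\sum_k\jb{\ell k}^{-r}\Big(\frac1N+\frac\ell{\jb k}\Big)\|D_k\Psi\|^2&\le C\beta,\label{high}\\
|\ev{D_k}|&\le C\jb k^2\beta\qquad\text{for all }k\in\Lambda.\label{mean}
\end{align}
\end{lemma}

\begin{proof}
For $\kappa_0\in\mathbb R^2$ let $\Sigma(\kappa_0)=\sum_{|\ell k-\kappa_0|\le2}\|D_k\Psi\|^2$. If $|\kappa_0|\le3$, then $\Sigma(\kappa_0)\le CN\beta^b$ by the form of $v_k$.

Let $3<|\kappa_0|\le N^{1/4}$ and $|\ell k-\kappa_0|\le2$. Take $\nu$ even and supported in the unit disc, and put
\[
\psi_k(\kappa)=\nu(\kappa-\ell k/2)\sin(\kappa\wedge\ell k/2).
\]
The number $\psi_k(\ell k')$ changes sign under $k'\mapsto k-k'$, and $[D_{k'},D_{k-k'}]=-2iS(k',k)D_k$. Therefore
\[
\frac1N\sum_{k'}\psi_k(\ell k')D_{k'}D_{k-k'}=-i\omega_kD_k,\qquad\omega_k=\frac1N\sum_{k'}\psi_k(\ell k')S(k',k)\ge C^{-1},
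\]
where we used \eqref{omega}. Only terms with both $\ell k'$ and $\ell(k-k')$ within distance $2$ of $\kappa_0/2$ contribute. Write the sine as a sum of two exponentials. Each satisfies the hypothesis of Lemma~\ref{lem:pauli}(b) up to a constant, with $\vartheta\cdot\kappa=\pm\kappa\wedge\kappa_0/2$. We obtain
\[
\Sigma(\kappa_0)\le C\,\Sigma(\kappa_0/2).
\]
Iteration gives $\Sigma(\kappa_0)\le C\jb{\kappa_0}^{r_0}N\beta$ for some $r_0\ge4$. For $|\kappa_0|>N^{1/4}$ the same bound follows from Lemma~\ref{lem:pauli}(a). This proves the part of \eqref{high} with weight $1/N$, for $r=r_0+3$. The other part follows, since $\ell/\jb k\le Cv_k$ for $0<\ell|k|\le1$ and $\ell/\jb k\le1/N$ for $\ell|k|>1$.

The operator $\|e_x\|^{-2}D(E_x)$ is the number of particles minus the number of holes in the orbital $e_x$. Its spectrum consists of integers, so $\pm D(E_x)\le\|e_x\|^{-2}D(E_x)^2$. By \eqref{Ex} and \eqref{high},
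\[
g_k|\ev{D_k}|\le\int|\ev{D(E_x)}|\,dx\le\frac2N\sum_jg_j^2\|D_j\Psi\|^2\le C\beta .
\]
This proves \eqref{mean} for $\ell|k|\le1$. Otherwise $|\ev{D_k}|\le N\beta^a\le|k|^2\beta^a$.
\end{proof}

We turn to the creation of magnon pairs. Cauchy--Schwarz and Lemma~\ref{lem:pauli}(a) bound the left side below only by $C\sqrt{\beta^a}$, which is too weak for a Gronwall argument.

\begin{lemma}\label{lem:pair}
Let $b_k=b(\tau W_k)$, $b'_k=b(\tau'W_k)$, $\xi\in\Lambda$ and $y_k=\ev{b_kb'_{\xi-k}}$. Then
\[
N^{-2}\sum_k\jb{\ell k}^{-r-4}|y_k|\le C\jb\xi\,\Xi .
\]
\end{lemma}

\begin{proof}
We show that $y_k$ is nearly independent of $k$ when $\beta$ is small. The Pauli principle then forces the common value to be small.

\emph{Step 1: reductions.} By \eqref{elem}, $\|b_k^*\Psi\|^2\le\|b_k\Psi\|^2+2N$. Since $\sum_k\jb{\ell k}^{-3}\jb k^{-2}\le C\log N$, Lemma~\ref{lem:pauli}(a) gives
\begin{equation}\label{hardy}
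\sum_k\jb{\ell k}^{-3}\jb k^{-2}\big(\|b_k\Psi\|^2+\|b_k^*\Psi\|^2\big)\le CN^2(\beta^a+\delta).
\end{equation}
From $|y_k|\le\|b_k^*\Psi\|\|b'_{\xi-k}\Psi\|$ we get
\begin{equation}\label{weak}
N^{-2}\sum_k\jb{\ell k}^{-3}\jb k^{-1}|y_k|\le C\,\Xi .
\end{equation}
As $\jb k\le\ell^{-1}\jb{\ell k}$, this proves the lemma for $\ell|\xi|>1$. So let $\ell|\xi|\le1$. Outside the set $I=\{k:0<\ell|k|\le N^{1/4}\}$ we have $\jb k\le C\jb{\ell k}^3$. Hence \eqref{weak} also bounds the contribution of $k\notin I$.

\emph{Step 2: comparing two momenta.} By \eqref{algebra},
\[
[D_{k'-k},b_kb'_{\xi-k'}]=-2iS(k',k)\,b_{k'}b'_{\xi-k'}-2iS(k'-k,\xi-k')\,b_kb'_{\xi-k},
\]
and $|S(k'-k,\xi-k')+S(k',k)|\le\ell^2|k'-k||\xi|$. For functions $\psi_k$ supported in $\{|\kappa|\le2\}$ put
\[
J_k=\frac1N\sum_{k'}\psi_k(\ell k')S(k',k)(y_{k'}-y_k).
\]
Suppose first that $\|\psi_k\|_{C^3}\le1$. Taking the expectation of the commutator, we find
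\[
|J_k|\le\|b_k\Psi\|\|\zeta_k\|+\|b_k^*\Psi\|\|\zeta_k'\|+C\ell\jb{\ell k}|\xi||y_k|,
\]
where
\[
\zeta_k=\frac1N\sum_{k'}\overline{\psi_k(\ell k')}\,(b'_{\xi-k'})^*D_{k-k'}\Psi,\qquad
\zeta'_k=\frac1N\sum_{k'}\psi_k(\ell k')\,b'_{\xi-k'}D_{k'-k}\Psi .
\]
Apply Lemma~\ref{lem:pauli}(b) to the $k$ in each square of side $1/\ell$. Only the vectors $D_{\pm j}\Psi$ with $j$ within $2/\ell$ of that square occur. Summing over the squares with \eqref{high} gives
\[
\sum_k\jb{\ell k}^{-r}\big(\|\zeta_k\|^2+\|\zeta_k'\|^2\big)\le CN\beta .
\]
By Cauchy--Schwarz, \eqref{hardy}, \eqref{weak} and $\ell^{-1}=\sqrt{2\pi N}$, it follows that
\[
N^{-2}\sum_{k\ne0}\jb{\ell k}^{-r}\frac{|J_k|}{\ell|k|}\le C\jb\xi\,\Xi.
\]
Since $J_k$ is linear in $\psi_k$, we have shown that
\begin{equation}\label{compare}
N^{-2}\sum_{k\in I}\jb{\ell k}^{-r-4}|J_k|\le C\jb\xi\,\Xi\qquad\text{whenever}\qquad\|\psi_k\|_{C^3}\le C\,\frac{\jb{\ell k}^4}{\ell|k|}.
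\end{equation}

\emph{Step 3: $y_k$ is nearly constant.} Let $U_1$ and $U_2$ be the discs of radius $1/4$ about $(1,0)$ and $(0,1)$. Fix nonzero functions $0\le\nu_i\in C_c^\infty(U_i)$, and let $\bar y$ be the average of $y_{k'}$ with weight $\nu_2(\ell k')$. For $\ell k\in U_1$ take
\[
\psi_k(\kappa)=\frac{\nu_2(\kappa)}{\sin(\kappa\wedge\ell k/2)}\Big(\frac1N\sum_{k'}\nu_2(\ell k')\Big)^{-1},
\]
and take $\psi_k=0$ otherwise. The sine is bounded away from zero on $U_2$, and $J_k=\bar y-y_k$. So \eqref{compare} gives
\begin{equation}\label{U1}
N^{-2}\sum_{\ell k\in U_1}|y_k-\bar y|\le C\jb\xi\,\Xi .
\end{equation}
Next, for $k\in I$ take $\psi_k(\kappa)=\omega_k^{-1}\nu_1(\kappa)\sin(\kappa\wedge\ell k/2)$, where now $\omega_k=N^{-1}\sum_{k'}\nu_1(\ell k')S(k',k)^2$. By \eqref{omega} this choice is allowed in \eqref{compare}. Moreover, $y_k+J_k$ is an average of the $y_{k'}$ with $\ell k'\in U_1$, with weights at most $C/N$. Hence
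\[
|y_k-\bar y|\le|J_k|+\frac CN\sum_{\ell k'\in U_1}|y_{k'}-\bar y| .
\]
Using \eqref{compare}, \eqref{U1} and $\sum_k\jb{\ell k}^{-3}\le CN$, we obtain
\begin{equation}\label{const}
N^{-2}\sum_{k\in I}\jb{\ell k}^{-r-4}|y_k-\bar y|\le C\jb\xi\,\Xi .
\end{equation}

\emph{Step 4: the constant is small.} By \eqref{Ex},
\[
\sum_kg_kg_{\xi-k}\,y_k=\int e^{i\xi\cdot x}\ev{b(\tau E_x)\,b(\tau'E_x)}\,dx .
\]
Let $f_\pm=e_x\otimes\alpha_\pm$, where $\alpha_\pm$ are unit eigenvectors of $m(x)\cdot\sigma$ with eigenvalues $\pm1$. By anticommutation, $b(\tau E_x)b(\tau'E_x)$ is a bounded multiple of $d(f_+)d(f_-)c(f_+)c(f_-)$. On $\mathcal F_p$ we may replace $c(f_+)$ by $c(qf_+)$ and $d(f_-)$ by $d(pf_-)$. Lemma~\ref{lem:semi}(i) and the last relation in \eqref{moyal} give $\|qf_+\|^2+\|pf_-\|^2\le C$, while $\|f_\pm\|^2\le2N$. Thus
\[
N^{-2}\Big|\sum_kg_kg_{\xi-k}\,y_k\Big|\le\frac CN\le C\,\Xi .
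\]
Since $\ell|\xi|\le1$, we have $\sum_{k\in I}g_kg_{\xi-k}\ge N/C$. Together with \eqref{const} and Step 1, this gives $N^{-1}|\bar y|\le C\jb\xi\Xi$. Inserting this bound in \eqref{const} proves the lemma.
\end{proof}

We now combine these estimates. We call a family $A=(A_k)_{k\in\Lambda}$ a \emph{field} if
\[
A_k=\theta_kX_kW_k,\qquad\|X_k\|_s\le C_s\jb{\ell k}^{-s}\quad\text{for all }s,
\]
and one of the following holds:
\begin{itemize}
\item[] type I: $\theta_k=1/N$;
\item[] type II: $\theta_k=(\ell/\jb k)^{1/2}$ and all $X_k$ are scalar.
\end{itemize}
If $A$ is a field, then $(A_{-k}^*)$ is a field of the same type. If $F=\cO(1)$, then $([F,A_k])$ is a field of type I. For type II this follows from \eqref{comm} and $\theta_k\ell^2\jb k\le\jb{\ell k}/N$.

\begin{lemma}\label{lem:quad}
Let $A$ and $B$ be fields and $O=\sum_k\Gamma(A_k)^*\Gamma(B_k)$. Then
\begin{equation}\label{quad}
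\Big|\ev{O-\Lin O}-\sum_k\langle A_k^d\Psi,B_k^d\Psi\rangle\Big|\le C\,\Xi+C\sqrt\ell\,\beta .
\end{equation}
Moreover,
\begin{equation}\label{good}
|\ev{O-\Lin O}|\le C(\beta+\delta),\qquad|\ev O|\le C(1+\beta).
\end{equation}
\end{lemma}

\begin{proof}
For a family of operators $Y=(Y_k)$ write $|Y|^2=\sum_k\|Y_k\Psi\|^2$. Expand $X_k=\sum_jX_{k,j}W_j$. The coefficients decay faster than any power of $\jb j\jb{\ell k}$, whereas a shift $k\mapsto k+j$ changes our weights only by a power of $\jb j$. We may therefore apply Lemmas~\ref{lem:pauli}(a) and~\ref{lem:charge} for each $j$ and then sum over $j$. Since $A_k^-=b([p,A_k])$ on $\mathcal F_p$, this gives
\begin{equation}\label{fieldbounds}
|A^-|+|A^{+*}|\le C\sqrt{\beta^a},\qquad|A^d|+|A^{d*}|\le C\sqrt\beta,\qquad|\ev{A_k^d}|\le C\beta^a+C\sqrt\ell\,\jb k^2\beta .
\end{equation}
The last bound uses \eqref{elem} for type I and \eqref{mean} for type II. We also have
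\begin{equation}\label{fieldbounds2}
\sum_k\|[p,A_k]\|^2\le C/N,\qquad|A_k^0|\le C_s\jb k^{-s}.
\end{equation}
The second bound follows from \eqref{trace}. For type II only the spin trace of $p-\frac12$ contributes to it, and that trace is $\cO(\ell^2)$. By \eqref{elem} and $\beta^a\le4$ we get $|A^+|\le C$. Thus $|\Gamma(A)|^2\le C(1+\beta)$, which proves the second bound in \eqref{good}.

Now insert \eqref{split} into $O$ and reverse the order of the factors in the products $A^{d*}B^+$, $A^{+*}B^d$ and $A^{+*}B^+$. The first two commutators create or annihilate a single pair, so they belong to $\Lin O$. The third is a constant plus $M_k^d$, where $M_k=[pA_k^*q,qB_kp]$. Suppressing the index $k$, we find
\begin{align*}
O-\Lin O=\sum_k\Big[&(A^d+A^-)^*(B^d+B^-)+B^+A^{d*}+B^dA^{+*}+B^+A^{+*}\\
&+\overline{A^0}B^d+B^0A^{d*}+M^d\\
&+A^{+*}B^-+A^{-*}B^+\Big].
\end{align*}
By \eqref{fieldbounds}, the expectation of the first line is $\sum_k\langle A_k^d\Psi,B_k^d\Psi\rangle$ up to $C\sqrt{\beta^a\beta}$. By \eqref{fieldbounds}, \eqref{fieldbounds2} and \eqref{elem}, the second line contributes at most $C\beta^a+C\sqrt\ell\beta$.

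In the third line, $A_k^{+*}B_k^-=b([p,A_k^*])\,b([p,B_k])$ on $\mathcal F_p$. Expanding the two commutators gives products $b(\tau W_{k+j})b(\tau'W_{-k+j'})$ of matrix units $\tau,\tau'$, with coefficients bounded by $C_sN^{-2}(\jb{\ell k}\jb j\jb{j'})^{-s}$. Lemma~\ref{lem:pair} with $\xi=j+j'$ bounds their total contribution by $C\Xi$. The last term is the adjoint of a term of this form. This proves \eqref{quad}, and with \eqref{fieldbounds} the first bound in \eqref{good}.
\end{proof}

\begin{corollary}\label{cor}
\begin{itemize}
\item[(a)] There is a constant $C_0$, depending only on the bounds on $m$, such that $\tilde\beta=\beta^c+C_0(\beta^a+\delta)$ satisfies
\[
\tfrac14(\beta+\delta)\le\tilde\beta\le C(\beta+\delta).
\]
\item[(b)] The bounds \eqref{good} hold for the operators
\[
N^{-1}\Gamma(F),\qquad[\Gamma(F),H_C],\qquad\ell^{-2}[\Gamma(\Pi\phi\Pi),H_C],\qquad\text{where }F=\cO(1).
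\]
\end{itemize}
\end{corollary}

\begin{proof}
(a) The family $A_k=\sqrt{v_k/2}\,W_k$ is a field of type II, and $H_C=\sum_k\Gamma(A_k)^*\Gamma(A_k)$. By \eqref{leak} and \eqref{fieldbounds2}, $|A^d|^2$ differs from $\frac12\beta^b$ by at most $C\beta^a$. So \eqref{quad} gives $|\beta^c-\frac12\beta^b|\le C\Xi+C\sqrt\ell\beta$. The claim follows from Young's inequality, as $N$ is large.

(b) For $O=N^{-1}\Gamma(F)$ we have $\|O\|\le C$ and $O-\Lin O=N^{-1}F^d$, so \eqref{elem} applies. The operator $[\Gamma(F),H_C]$ is a sum of two operators of the form treated in Lemma~\ref{lem:quad}.

For the third operator, commute with each of the two factors in \eqref{HC} and shift $k$ by $j$ in one of the resulting sums. This gives
\begin{equation}\label{drift}
i\ell^{-2}[\Gamma(\Pi\phi\Pi),H_C]=\sum_{k,j}\alpha_{k,j}\,\Gamma(W_k)^*\Gamma(W_{k+j}),\qquad
\alpha_{k,j}=\hat\phi_jg_j\,(v_k-v_{k+j})\,\ell^{-2}S(j,k).
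\end{equation}
Here $\ell^{-2}|S(j,k)|\le|j||k|$. If $|j|\le|k|/2$, the mean value theorem gives
\[
|v_k-v_{k+j}|\le C|j|\,\ell|k|^{-2}e^{-\ell^2|k|^2/16}.
\]
If $|j|>|k|/2$, we use $|v_k-v_{k+j}|\le\ell$ and $g_j\le e^{-\ell^2|k|^2/16}$. Since $\hat\phi_j$ decays rapidly, in both cases
\[
|\alpha_{k,j}|\le C_s\,\ell\jb k^{-1}e^{-\ell^2|k|^2/16}\jb j^{-s}.
\]
Hence \eqref{drift} has the form required in Lemma~\ref{lem:quad}, with two fields of type II, the first being $(\ell/\jb k)^{1/2}e^{-\ell^2|k|^2/32}W_k$.
\end{proof}

\subsection{Bound on $d_t\beta^a$}

Now let $m\in\mathcal G$ and let $\Psi=\Psi_t$ solve \eqref{schr}. The operator $X=\ell^{-2}[h+h_1,p]-i\,d_tp$ satisfies $X=X^\off=-X^*$. Define the self-adjoint operators $Z=[X,p]$ and $K=\ell^{-2}(h^\off+h_1)-Z$. Then $[Z,p]=X$, and therefore
\begin{equation}\label{KZ}
i\,d_tp=[K,p],\qquad H_N=R+\ell^2\Gamma(K)+\ell^2\Gamma(Z)+\text{const}.
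\end{equation}
By Lemma~\ref{lem:semi}, $Z=\cO(\ell^2)$ and $K=\ell^{-2}\Pi\phi\Pi+\cO(1)$.

\begin{lemma}\label{lem:dta}
$|d_t\beta^a|\le C(\beta+\delta)$.
\end{lemma}

\begin{proof}
Since $\cN=2\Gamma(q)+\Tr q$ and $2\ell^{-2}/N=4\pi$, equation \eqref{KZ} gives
\[
d_t\beta^a=4\pi\ev{i[R,\Gamma(q)]}+2N^{-1}\ev{\Gamma(i[Z,q])}.
\]
The second term is $O(\ell^2)$. The operator $\Gamma(q)$ is constant on $\Omega$ and on the one-pair states, so $\Lin R=0$ implies $\Lin[R,\Gamma(q)]=0$. Moreover, $[R,\Gamma(q)]=[H_C,\Gamma(q)]-\Gamma([h^\off,q])$. The first term is therefore bounded by Corollary~\ref{cor}(b).
\end{proof}

\subsection{Bound on $d_t\beta^c$}

\begin{lemma}\label{lem:dtc}
$|d_t\beta^c|\le C(\beta+\delta)$.
\end{lemma}

\begin{proof}
The operator $R$ commutes with itself, so by \eqref{KZ}
\[
d_t\beta^c=\ev Y+\ev{i[\Gamma(Z),R]},\qquad Y=d_tR+i[\Gamma(K),R].
\]
By Corollary~\ref{cor}(b) and $Z=\cO(\ell^2)$, the last term is at most $C\ell^2(1+\beta)$.

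Let $U_t$ be the propagator generated by $\Gamma(K_t)$. By \eqref{KZ} it maps $\Omega_0$ to $\Omega_t$ up to a phase, and the one-pair states at time $0$ onto those at time $t$. So the matrix elements of $U_t^*R_tU_t$ between $\Omega_0$ and the states with at most one pair vanish for all $t$. Differentiating them shows that $\Lin Y=0$. By \eqref{R},
\[
Y=i[\Gamma(K),H_C]-\Gamma\big(d_t(h^\off)+i[K,h^\off]\big)+\text{const}.
\]
The argument of the last $\Gamma$ is $\cO(\ell^2)$ by Lemma~\ref{lem:semi} and \eqref{comm}, because $\Pi\phi\Pi$ is scalar. Corollary~\ref{cor}(b) now gives $|\ev Y|=|\ev{Y-\Lin Y}|\le C(\beta+\delta)$.
\end{proof}

\subsection{Bound on $\beta$}

\begin{lemma}\label{lem:gronwall}
For $t\in[0,T]$ we have $\beta(t)\le4e^{Ct}\,\tilde\beta(0)$.
\end{lemma}

\begin{proof}
Lemmas~\ref{lem:dta} and~\ref{lem:dtc} and Corollary~\ref{cor}(a) give $|d_t\tilde\beta|\le C\tilde\beta$. Gronwall's inequality and Corollary~\ref{cor}(a) yield the claim.
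\end{proof}

\section{Initial conditions}\label{sec:init}

\begin{lemma}\label{lem:init}
We have $N^{-1}\Tr|\gamma_0-p_0|\le C\varepsilon_N$ and $\tilde\beta(0)\le C\varepsilon_N$. If $\Psi_0=\Omega_0$, then $a_N+b_N\le C/N$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:semi}(i) gives $\|p-P[m]\|\le C/N$. This proves the first bound, and Lemma~\ref{lem:rdm} then gives $\beta^a(0)\le C\varepsilon_N$. By \eqref{R},
\[
\beta^c=\ev{H_C}-\langle\Omega,H_C\Omega\rangle-\Tr h^\off(\gamma-p).
\]
By Lemma~\ref{lem:semi}, at time zero this is at most $b_N+C/N+CN^{-1}\Tr|\gamma_0-p_0|$. The last claim follows from parts (i) and (iii) of that lemma.
\end{proof}

\section{Proof of Theorems~\ref{thm:dyn} and~\ref{thm:gs}}\label{sec:proof}

Put $u(F)=N^{-1}\Tr F(\gamma-p)$. By Lemma~\ref{lem:rdm}, \eqref{split} and \eqref{elem},
\begin{equation}\label{u}
|u(F)|\le\|F\|\sqrt{2\beta^a},\qquad|u(F)-u(F^\off)|\le\|F\|\,\beta^a .
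\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
Lemmas~\ref{lem:gronwall} and~\ref{lem:init} give $\beta(t)\le C\varepsilon_N$ on $[0,T]$. So \eqref{m1} and \eqref{m4} follow from Lemma~\ref{lem:rdm}. The statement about Slater data is contained in Lemmas~\ref{lem:semi}(i) and~\ref{lem:init}.

For the remaining two estimates we show that
\begin{equation}\label{dual}
|u_{t_*}(\Op(w_*\cdot\sigma))|\le C\varepsilon_N
\end{equation}
for every $t_*\in[0,T]$ and every smooth $w_*:\TT\to\mathbb R^3$. If $w_*$ is parallel to $m_{t_*}$ at each point, then $\Op(w_*\cdot\sigma)^\off=\cO(\ell^2)$, and \eqref{dual} follows from \eqref{u}. We may thus assume that $w_*\perp m_{t_*}$. By Lemma~\ref{lem:linear} there is $w_t\perp m_t$, with $w_{t_*}=w_*$ and with all derivatives bounded uniformly in $N$, such that
\begin{equation}\label{adjoint}
\partial_tw+w'\ \text{ is parallel to }m,\qquad w':=-\{\phi,w\}+(\mu\Delta m+z)\times w+\mu\Delta(w\times m).
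\end{equation}
Let $F=\Op(w\cdot\sigma)$ and $O=2\pi i[H_N,\Gamma(F)]$. Then
\[
d_t\big(u(F)\big)=u(d_tF)+\ev O-N^{-1}\Tr F\,d_tp .
\]
Since $[h_1,F]=\cO(\ell^2)$, Corollary~\ref{cor}(b) allows us to replace $O$ by $\Lin O$ at the cost of an error $C\varepsilon_N$. By \eqref{HF}, for every Slater determinant
\[
\langle\Omega,O\Omega\rangle=2\pi i\Tr\big((h+h_1)[F,p]\big).
\]
For our $p$ this equals $N^{-1}\Tr F\,d_tp+O(\ell^2)$, by Lemma~\ref{lem:semi}(iv). The gradient of this expression with respect to $p$ is $N^{-1}F'$, where
\[
F'=i\ell^{-2}\big([h+h_1,F]+\cV([F,p])\big).
\]
Together with \eqref{u}, we obtain
\[
\big|d_t\big(u(F)\big)-u\big((d_tF+F')^\off\big)\big|\le C\varepsilon_N .
\]
Now $[F,p]=i\Op((w\times m)\cdot\sigma)+\cO(\ell^2)$. By Lemma~\ref{lem:semi}(ii) and \eqref{moyal}, $F'$ is the sum of $\Op(w'\cdot\sigma)$, a term $\cO(\ell)$ and a scalar term $\cO(\ell^{-1})$. So \eqref{adjoint} and \eqref{comm} give $(d_tF+F')^\off=\cO(\ell)$. Hence
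\[
\big|d_t\big(u(F)\big)\big|\le C\ell\sqrt{\varepsilon_N}+C\varepsilon_N\le C\varepsilon_N .
\]
By Lemma~\ref{lem:init}, $|u_0(F_0)|\le C\varepsilon_N$, and \eqref{dual} follows.

Estimate \eqref{m2} follows from \eqref{dual}, \eqref{moyal} and Lemma~\ref{lem:semi}(i). For \eqref{m3} let $A=\Pi f\Pi$, where we may take $f$ real. Then
\[
\Big\langle\Psi,\sum_if(x_i)\Psi\Big\rangle=\tfrac12\Tr A+A^0+\ev{D(A)}+u(NA^\off).
\]
By \eqref{Ex} and \eqref{A0}, the first two terms equal $N\int f+\int f\cQ[m]+O(\ell^2)$. The third is at most $C\beta$ by \eqref{mean}. Finally, \eqref{moyal} and \eqref{comm} give
\[
NA^\off=\frac1{4\pi}\Op\big((m\times\{f,m\})\cdot\sigma\big)+\cO(\ell^2),
\]
so \eqref{dual} bounds the last term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gs}]
By \eqref{R} and \eqref{split}, every state satisfies
\[
\ev{H_N}-\langle\Omega,H_N\Omega\rangle=\beta^c+\ev{h_1^d}+N\,u\big((h+h_1)^\off\big).
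\]
With our choice of $z$, Lemma~\ref{lem:semi}(ii) gives $h+h_1=(p-\frac12)_H-\frac12\lambda\ell^2\Op(m\cdot\sigma)+\cO(\ell^4)$. Hence $(h+h_1)^\off=\cO(\ell^3)$. By \eqref{u}, the last term is at most $C_\lambda\ell\sqrt{\beta^a}\le\beta^a+C_\lambda\delta$ in absolute value.

Further, $\|h_1-\frac12\lambda\ell^2(q-p)\|\le C_1\ell^2$ for large $N$, with $C_1$ independent of $\lambda$. Since $(q-p)^d=\cN$, it follows that $\ev{h_1^d}\ge(\lambda/4\pi-C_1)\beta^a$. If $\lambda/4\pi\ge C_0+C_1+1$, Corollary~\ref{cor}(a) yields
\[
\ev{H_N}\ge\langle\Omega,H_N\Omega\rangle+\tfrac14\beta-C_\lambda\delta .
\]
Using $\Omega$ as a trial state, we get the energy asymptotics from Lemma~\ref{lem:semi}(iii). We also get $\beta\le C_\lambda\delta$ for every ground state, and Lemma~\ref{lem:rdm} completes the proof.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:semi}]
(i) Let $M=\Pi(m\cdot\sigma)\Pi$. Since $\{m\cdot\sigma,m\cdot\sigma\}=8\pi i\,\cQ[m]\,m\cdot\sigma$, formula \eqref{moyal} gives
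\[
M^2=1+\Op\Big(\frac{\ell^2}2\,m\cdot\Delta m-\frac2N\cQ[m]\,m\cdot\sigma\Big)+\cO(\ell^4).
\]
For each $s$ and large $N$, the binomial series for $(M^2)^{-1/2}$ converges in $\|\cdot\|_s$, and it can be differentiated in $t$ term by term. Inserting its first two terms into $2p-1=M(M^2)^{-1/2}$ gives the expansion. Its trace is $\Tr p=N+\deg m+O(\ell^2)$. The error vanishes because $\Tr p$ is an integer.

(ii) The term $\Op(w\cdot\sigma)$ does not contribute to $X_H$. The claims about $X_H$ follow from \eqref{trace} and (i). The second part of $\cV$ multiplies $W_j$ by
\[
\sum_kv_k\big(1-\cos(\ell^2k\wedge j)\big)=\frac{\ell^4|j|^2}4\sum_kv_k|k|^2+O(\ell^4|j|^4),
\]
where we used the square symmetry of $\Lambda$. The Fourier transform of $|\kappa|e^{-|\kappa|^2/2}$ decays like $|x|^{-3}$. So Poisson summation gives
\[
\sum_kv_k|k|^2=2\pi\sum_k|\ell k|e^{-|\ell k|^2/2}=\ell^{-2}\big(\sqrt{\pi/2}+O(\ell^3)\big).
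\]
The multiplier is therefore $\mu\ell^2|j|^2+O(\ell^4|j|^4)$, as claimed. The bound on $h^\off$ follows from \eqref{comm}.

(iii) By (i) and \eqref{trace}, the direct part of \eqref{HF} is
\[
\tfrac12\sum_kv_k|\Tr W_k(p-\tfrac12)|^2=\frac\ell2\int\cQ[m]\,(V*\cQ[m])+O(\ell^3).
\]
By (ii) and \eqref{moyal}, the rest is $\frac14N\mu\ell^2\int|\nabla m|^2+O(\ell^2)$, and $N\ell^2=1/2\pi$. In the same way, $h_1^0=\int\phi\cQ[m]-\frac1{4\pi}\int z\cdot m+O(\ell^2)$.

(iv) The bound on $d_t(h^\off)$ follows by applying (ii) to $d_tp=\frac12\Op(\partial_tm\cdot\sigma)+\cO(\ell^2)$. Up to a scalar term $\cO(\ell^2)$ and a term $\cO(\ell^4)$,
\[
h+h_1=\Op\big(\phi+\ell V*\cQ[m]\big)-\tfrac12\ell^2\Op\big((\mu\Delta m+z)\cdot\sigma\big).
\]
By \eqref{moyal} and \eqref{comm}, it follows that
\[
\ell^{-2}[h+h_1,p]=\frac i2\Op\Big(\big(\{\phi+\ell V*\cQ[m],m\}+m\times(\mu\Delta m+z)\big)\cdot\sigma\Big)+\cO(\ell^2).
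\]
Now use \eqref{skkr}.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $m:[0,T]\times\TT\to S^2$ be smooth. Equation \eqref{adjoint} has a smooth solution $w\perp m$ with any prescribed smooth tangent value at one time. Its derivatives are bounded in terms of $T$ and the derivatives of $m$, $\phi$, $z$ and the datum. If $m$ solves \eqref{skkr} with $\ell=0$, then $\mathcal G$ contains an element $m+O(\ell)$ with the same initial value.
\end{lemma}

\begin{proof}
For $w\perp m$ let $\nabla_tw$ and $\nabla_jw$ be the components of $\partial_tw$ and $\partial_jw$ orthogonal to $m$. Consider
\begin{equation}\label{lin}
\nabla_tw=\mu\,m\times\sum_{j=1}^2\nabla_j^2w+\partial_1\phi\,\nabla_2w-\partial_2\phi\,\nabla_1w+Bw+w_s,
\end{equation}
where $B$ is a smooth real-linear map of the tangent planes and $w_s\perp m$ is smooth. The map $m\times$ is antisymmetric and commutes with the covariant derivatives. Commutators of covariant derivatives are of order zero. Integration by parts therefore gives
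\[
\big|d_t\|w\|_{H^s}^2\big|\le C_s\big(\|w\|_{H^s}^2+\|w_s\|_{H^s}^2\big)
\]
for the covariant Sobolev norms. The upper bound persists in the direction of solving if a small parabolic term is added. Letting that term tend to zero solves \eqref{lin} in both time directions with the stated bounds.

The tangential part of $\Delta w$ is $\sum_j(\nabla_j^2w-(\partial_jm\cdot w)\partial_jm)$. So \eqref{adjoint} has the form \eqref{lin}.

Now let $m$ solve \eqref{skkr} with $\ell=0$, and consider for $w\perp m$
\[
\partial_tw=\{\phi,w\}+w\times(\mu\Delta m+z)+\mu\,m\times\Delta w+\{V*\cQ[m],m\},\qquad w_0=0 .
\]
The normal component of this equation holds automatically, and the tangential component has the form \eqref{lin}. By Taylor expansion, $(m+\ell w)/|m+\ell w|$ belongs to $\mathcal G$.
\end{proof}

\medskip
\noindent\small\emph{Terminology.} The number of electrons in a smoothly bounded region, as used in the abstract, means the smeared count $\sum_if(x_i)$ with $f\in C^\infty(\TT)$, as in \eqref{m3}. No claim is made for sharp indicator functions.

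\end{document}
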